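\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbf G}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
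\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fD}{\mathfrak D}
\newcommand{\bR}{\overline R}
\newcommand{\bS}{\overline S}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cox}{Cox}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}

\title{Smooth images of locally horospherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth finite image of a projective toroidal spherical variety is spherical. No equivariance is assumed, and the target is not assumed to have any automorphisms. The result applies to all wonderful varieties and regular group compactifications, and more generally to \textit{locally horospherical} varieties. It extends theorems of Lazarsfeld, Hwang--Mok and Lau on images of flag varieties, and it contains the Occhetta--Wi\'sniewski conjecture on images of toric varieties. The proof degenerates the Cox ring of the target to a ring of sections on a horospherical stack, and then lifts the symmetries of that stack.
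\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Spherical varieties are the normal varieties on which a Borel subgroup of a reductive group has an open orbit. They include toric varieties, flag varieties, and the wonderful compactifications of groups and symmetric spaces. Luna--Vust theory describes these varieties and their equivariant morphisms by coloured fans \cite{Kno91,Tim11}, and Monahan \cite{Mon23} extended this dictionary to horospherical stacks.

The dictionary does not cover morphisms which ignore the group. The basic question about such morphisms is whether a smooth image of a spherical variety is again spherical. If the fibres are connected, then the action descends by Blanchard's lemma, so the question is really about finite morphisms. Here the action usually does not descend, and one has to construct a new action on the target.

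This question has a long history. Lazarsfeld \cite{Laz84} proved that a smooth finite image of $\PP^n$ is $\PP^n$, as conjectured by Remmert and Van de Ven. Paranjape and Srinivas \cite{PS89} treated quadrics, Hwang and Mok \cite{HM99} treated flag varieties of Picard number one, and Lau \cite{Lau09} treated all flag varieties of simple groups. Occhetta and Wi\'sniewski \cite{OW02} proved that a smooth image of Picard number one of a complete toric variety is a projective space, and they conjectured that every smooth image is toric. Achinger, Witaszek and Zdanowicz \cite{AWZ21} reduced this conjecture to a conjecture on Frobenius liftings. We know of no proof of it in the literature, and of no general result for wonderful varieties of positive rank.

In this paper we answer the question for a class which contains all of these varieties, with no restriction on the Picard number of the target.

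\subsection*{Summary of results}

We work over $\C$, and $G$ is a connected reductive group. A spherical $G$-variety is \textit{locally horospherical} if, in the local structure theorem, the centre of each Levi subgroup separates the simple summands of the coordinate ring of the slice (Definition \ref{def:LH}). All toroidal spherical varieties and all horospherical varieties have this property, whatever their singularities.

\begin{theorem*}[Theorem \ref{thm:main}]
Let $X$ be a projective locally horospherical $G$-variety, and let $X\to Y$ be a finite surjective morphism onto a smooth projective variety. Then $Y$ is spherical for the product of a finite cover of $G$ with a torus.
\end{theorem*}

In particular, every smooth finite image of a wonderful variety, or of a projective toroidal compactification of a reductive group or a symmetric space, is spherical. Since the theorem controls the new group, we also obtain the following.

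\begin{corollary*}[Corollary \ref{cor:toric}]
A smooth projective image of a complete toric (resp.\ horospherical) variety is toric (resp.\ horospherical).
\end{corollary*}

The proof studies the Cox ring $R$ of $Y$ inside the corresponding section ring $S$ of $X$. Composing a vector field $R\to S$ with an $R$-linear map $S\to R$ gives a derivation of $R$, and the task is to show that there are enough of these. There are three steps.
\begin{itemize}[leftmargin=2.5em]
\item In Section \ref{sec:covers} we degenerate $R\subseteq S$ along valuations all of whose extensions are $G$-invariant, in such a way that these derivations lift.
\item In Section \ref{sec:terminal} we show that the last degeneration is a ring of sections on a product of a flag variety and weighted projective stacks.
\item In Section \ref{sec:proof} we lift the coordinates of the weighted projective factors to free variables of $R$, and we construct the group action.
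\end{itemize}

The degenerations are modelled on Popov's horospherical contraction \cite{Pop86}, and we find them using Koll\'ar components \cite{Xu14,LX20}. The case of Picard number one is treated in Appendix \ref{sec:appendix} by the method of Hwang and Mok \cite{HM99,HM04}.

\subsection*{Comments on general spherical varieties}

We do not prove the theorem for arbitrary spherical varieties. The local hypothesis is used once, in Proposition \ref{prop:smooth}, to show that the degeneration of $Y$ is smooth near the centre of the valuation. The rest of the argument applies to any projective spherical $X$. For a surjective morphism which is not finite, the theorem applies when the Stein factorization is locally horospherical.

\section{Notation for spherical varieties}

Let $\fg$ be the Lie algebra of $G$ and let $B$ be a Borel subgroup. We replace $G$ by a finite cover, so that line bundles on normal $G$-varieties can be linearized. Traces of finite extensions are normalized by $\Tr(1)=1$. A \textit{divisorial valuation} is a positive rational multiple of the order of vanishing along a prime divisor on some model.

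\subsection{Spherical varieties}

We use the following standard facts; see \cite{Tim11}, and see \cite{Bri97} for (S4).
\begin{enumerate}[leftmargin=1.3cm,label=(S\arabic*)]
\item A normal projective $G$-variety is spherical if and only if the sections of every linearized line bundle form a multiplicity free module. Spherical varieties are rational, have rational singularities, and have finitely generated rings of global functions. Their $G$-stable subvarieties are spherical. In the projective case, the nef cone is polyhedral.
\item A multiplicity free domain $S=\bigoplus_{\chi\in\Xi}V_\chi$ is finitely generated and normal if and only if the monoid $\Xi$ is finitely generated and saturated. An invariant valuation is constant on each $V_\chi\setminus\{0\}$, and so is identified with a linear function of $\chi$. These functions form a convex cone, and those in its linear part define gradings of $S$.
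\item A spherical variety has smooth toroidal resolutions, on which a given invariant ideal can be made invertible. The boundary of such a resolution has simple normal crossings, and the monomial valuations along it are invariant.
\item There is a $B$-semi-invariant anticanonical section $\sigma$, which is a wedge product of vector fields from $\fg$. On every embedding it vanishes along all colour divisors, and to order exactly one along all $G$-stable prime divisors.
\end{enumerate}

\subsection{Locally horospherical varieties}

Let $O$ be an orbit in a spherical $G$-variety $X$. The points whose $B$-orbit closure contains $O$ form an affine open set $X_O$. Its stabilizer is a parabolic subgroup $Q$. The local structure theorem gives a Levi decomposition $Q=Q_u\rtimes L$ and an isomorphism $X_O\cong Q_u\times Z_O$, where $Z_O$ is an affine spherical $L$-variety.

\begin{definition}[Locally horospherical variety]\label{def:LH}
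We call $X$ \textit{locally horospherical} if, for every orbit $O$, the connected centre of $L$ acts on distinct simple summands of $\C[Z_O]$ by distinct characters.
\end{definition}

\begin{example}
If $X$ is toroidal, then $[L,L]$ acts trivially on $Z_O$, so $X$ is locally horospherical. A horospherical variety is locally horospherical once we enlarge $G$ by the torus $\Aut^G(X)$. The class is closed under products.
\end{example}

\begin{theorem}[Smooth images]\label{thm:main}
Let $X$ be a projective locally horospherical $G$-variety, and let $f:X\to Y$ be a finite surjective morphism onto a smooth projective variety. Then
\[
\Cox(Y)=R_0[x_1,\dots,x_n]
\]
for some homogeneous variables $x_i$ and a graded subalgebra $R_0$ with an action of $G$. As a $\Pic(Y)$-graded $G$-module, $R_0$ embeds in $\bigoplus_{\cL\in\Pic(Y)}H^0(X,f^*\cL)$. In particular, $Y$ is a spherical $G\times\Gm^n$-variety.
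\end{theorem}

The proof is completed in Section \ref{sec:proof}.

\begin{corollary}[Toric and horospherical images]\label{cor:toric}
Let $X\to Y$ be a surjective morphism onto a smooth projective variety. If $X$ is a complete toric (resp.\ horospherical) variety, then $Y$ is toric (resp.\ horospherical).
\end{corollary}

\begin{proof}
The Stein factorization is toric (resp.\ horospherical) and projective, so we may assume that the morphism is finite. In the toric case $G\times\Gm^n$ is a torus. In the horospherical case the connected centre of $G$ separates the simple summands of each $H^0(X,f^*\cL)$. Hence the connected centre of $G\times\Gm^n$ separates those of each $H^0(Y,\cL)$. So $\Cox(Y)$ is graded by highest weights, which means that $Y$ is horospherical.
\end{proof}

\begin{example}
A generic projection $G/P\to\PP^{\dim G/P}$ shows that $f$ need not be equivariant. Smoothness of $Y$ is necessary. If $H\subseteq GL_3$ is a finite irreducible subgroup which acts on $\PP^2$ freely in codimension one, then $\PP^2/H$ has no nonzero vector fields.
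\end{example}

\section{Spherical covers and their degenerations}\label{sec:covers}

\subsection{Spherical covers}

\begin{definition}[Spherical cover]
A \textit{spherical cover} is a finite extension $R\subseteq S$ of finitely generated normal domains which satisfies the following conditions.
\begin{enumerate}[leftmargin=1.6cm,label=(SC\arabic*)]
\item $R$ is graded by a lattice $\Gamma$ which is generated by its degrees, and $S$ is compatibly graded by $\Gamma_\Q$. The degree zero part of $S$ is $\C$, and the degrees span a strongly convex cone.
\item $G$ acts on $S$ by graded automorphisms, and each graded piece is multiplicity free.
\item The canonical module of $R$ is free.
\end{enumerate}
A \textit{trace field} is a derivation $\mu\circ\xi:R\to R$, where $\xi\in\fg$ and $\mu:S\to R$ is a homogeneous $R$-linear map.
\end{definition}

\begin{example}[The Cox cover]\label{ex:cox}
In Theorem \ref{thm:main}, $Y$ is unirational, so $\Pic(Y)$ is a lattice. Put
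\[
R=\bigoplus_{\cL\in\Pic(Y)}H^0(Y,\cL),\qquad S=\bigoplus_{\cL\in\Pic(Y)}H^0(X,f^*\cL).
\]
Then $S$ is finitely generated by (S1) and integral over $R$, so $R$ is finitely generated. The Cox ring $R$ is factorial, so $R\subseteq S$ is a spherical cover.
\end{example}

\begin{notation}
Let $T$ be the torus with character lattice $\Gamma$. Then $\Spec S$ is spherical for the product $\GG$ of $G$ with a finite cover of $T$. We write $S=\bigoplus_{\chi\in\Xi}V_\chi$ as a $\GG$-module. Let $K\subseteq K'$ be the fields of degree zero fractions of $R\subseteq S$.

Since $R$ is a direct summand of $S$, it has rational singularities. Thus it is Gorenstein and canonical. Fix a homogeneous volume form $\Omega$ generating $\omega_R$, and let $\kappa\in\Gamma$ be its degree. Let $r\in\omega_S$ be its pullback, so that the divisor of $r$ is the ramification divisor. For a divisorial valuation $v=c\ord_E$ of $\Frac R$, put $A(v)=c(1+\ord_E\Omega)$. The same formula computes $A(v)$ from $r$ and any extension of $v$.
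\end{notation}

\subsection{Balanced valuations}

\begin{definition}[Balanced]
A $T$-invariant divisorial valuation of $\Frac R$ is \textit{balanced} if all of its extensions to $\Frac S$ are $G$-invariant. It is \textit{toric} if it is trivial on $K$, that is, if it is given on homogeneous elements by a linear function of the degree. A nonzero homogeneous ideal $\fa\subseteq R$ is \textit{balanced} if the integral closure of $\fa S$ is $G$-stable.
\end{definition}

\begin{remark}[Basic properties]\label{rmk:basic}
\leavevmode
\begin{enumerate}[leftmargin=1cm]
\item Sums and products of balanced ideals are balanced. The Rees valuations of a balanced ideal $\fa$ are balanced, because their extensions are Rees valuations of $\fa S$.
\item Let $\bigoplus_m A_m\subseteq\bigoplus_m R_{m\gamma}$ be a subalgebra whose integral closure in $\bigoplus_m S_{m\gamma}$ is $G$-stable and finitely generated. For sufficiently divisible $m$, the space $A_m$ generates a balanced ideal if it is nonzero. This applies to $A_m=R_{m\gamma}$.
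\item Let $v$ be balanced, with extensions $v_1,\dots,v_s$. Then (2) applies to $A_m=\{a\in R_{m\gamma}:v(a)\geq mt\}$ for $t\in\Q$. Indeed, characteristic polynomials show that the integral closure is defined by $\min_i v_i\geq mt$.
\item A torus-invariant valuation $u$ of $\Frac S$ is $G$-invariant if its restriction to $K'$ is. Indeed, for homogeneous $b\in S$, the map $g\mapsto u(gb/b)$ is then a homomorphism $G\to\Q$ with finite image. So a non-toric balanced valuation exists if and only if some divisorial valuation of $K$ has only $G$-invariant extensions to $K'$.
\end{enumerate}
\end{remark}

\begin{lemma}[Log canonical places]\label{lem:lc}
A divisorial valuation $v$ which computes the log canonical threshold of a balanced ideal $\fa$ is $T$-invariant and balanced.
\end{lemma}

\begin{proof}
Let $u$ be any extension of $v$. Choose a smooth toroidal resolution of $\Spec S$ on which $\fa$ becomes invertible, and let $\partial$ be its boundary. Then $\fa$ is cosupported on $\partial$. Let $a(u)\geq0$ be the log discrepancy of $u$ with respect to $\partial$. Let $u_0$ be the monomial valuation which agrees with $u$ on the components of $\partial$ through the centre of $u$.

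View $r$ as a section of the log canonical bundle. We have $u_0(\fa)=u(\fa)$ and $u_0(r)\leq u(r)$, so
\[
A(v)=a(u)+u(r)\geq a(u)+A(u_0|_{\Frac R}).
\]
Since $v$ minimizes $A(v)/v(\fa)$, we get $a(u)=0$. Hence $u=u_0$, which is $\GG$-invariant by (S3).
\end{proof}

\subsection{Degenerations}

\begin{proposition}[Trace fields lift]\label{prop:degenerate}
Let $v$ be a non-toric balanced valuation such that $R'=\gr_vR$ is normal, and let $v_1$ be an extension of $v$. Then there is a spherical cover $R'\subseteq S'$, where $S'\subseteq\gr_{v_1}S$ is a $G$-stable subring with the same fraction field. Every trace field of $R'\subseteq S'$ is induced by a trace field of $R\subseteq S$.
\end{proposition}

\begin{proof}
Rescale $v$ so that all of its extensions $v_1,\dots,v_s$ take integer values, and put $\overline v=\min_iv_i$. Consider the extended Rees algebras
\[
\cR=\bigoplus_{m\in\Z}R_{v\geq m}\,t^{-m}\ \subseteq\ \cS=\bigoplus_{m\in\Z}S_{\overline v\geq m}\,t^{-m}.
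\]
The ring $\cS$ is multiplicity free for $\GG\times\Gm$, and its weights are the pairs $(\chi,m)$ with $\chi\in\Xi$ and $m\leq v_i(\chi)$ for all $i$. By (S1) and (S2), it is finitely generated and Cohen--Macaulay. It is integral over $\cR$, and the trace splits the inclusion. So $\cR$ is finitely generated, normal and Cohen--Macaulay. Since $t\in\cR$ is prime and $\cR[t^{-1}]=R[t^{\pm1}]$, the module $\omega_\cR$ is free. Hence $\omega_{R'}$ is free, and $\operatorname{Ext}^1_\cR(\cS,\cR)=0$.

Let $S'$ be the image of $\cS/t\cS$ in $\gr_{v_1}S$. It is finite over $R'$. Its weight monoid $\{\chi\in\Xi:v_1(\chi)=\overline v(\chi)\}$ is saturated, so it is normal. By weak approximation in $K'$, there is a homogeneous $b\in S$ with $v_1(b)<v_i(b)$ for all $i\neq1$. Multiplication by a high power of $\ini b$ moves any element of $\gr_{v_1}S$ into $S'$, so the fraction fields agree. Thus $R'\subseteq S'$ is a spherical cover, graded by a sublattice of $\Gamma\oplus\Z$ of rank $\operatorname{rank}\Gamma+1$.

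Let $\mu':S'\to R'$ be homogeneous and $R'$-linear. By the vanishing of $\operatorname{Ext}^1$, the composite $\cS\to S'\to R'=\cR/t\cR$ lifts to a homogeneous $\cR$-linear map $\cS\to\cR$. Setting $t=1$ gives $\mu:S\to R$, and $\mu\circ\xi$ induces $\mu'\circ\xi$ for every $\xi\in\fg$.
\end{proof}

\subsection{Existence of normal degenerations}

For a balanced valuation $v$, put
\[
\tau(v)=\sup\{v(a)/m:\ m>0,\ 0\neq a\in R_{m\kappa}\}.
\]
The next two lemmas treat the cases $\tau(v)>A(v)$ and $\tau(v)\leq A(v)$.

\begin{lemma}\label{lem:kollar}
If a balanced valuation $v$ satisfies $\tau(v)>A(v)$, then there is a non-toric balanced valuation whose associated graded ring is normal.
\end{lemma}

\begin{proof}
Twisting $v$ by a linear function $\theta$ of the degree adds $\theta(\kappa)$ to both $\tau(v)$ and $A(v)$. So we may assume that $v$ is centred at the vertex of $\Spec R$. Choose a rational number $t$ with $A(v)<t<\tau(v)$. By Remark \ref{rmk:basic}, for divisible $m$ the elements of $R_{m\kappa}$ with $v\geq mt$ generate a balanced ideal. Add to it high powers of the balanced ideals $(R_{m\gamma})$, where $\gamma$ runs over the degrees of generators of $R$. We get a balanced ideal $\fa$, primary to the vertex, with $v(\fa)\geq mt$. In particular $\lct(\fa)<1/m$.

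The threshold of such an ideal on a klt singularity is computed by a Koll\'ar component $v'$: apply \cite[Proposition 2.10]{LX20} to a dlt modification, or see \cite[Lemma 1]{Xu14}. The ring $\gr_{v'}R$ is the ring of an orbifold cone over that component, so it is normal \cite[Section 2.4]{LX20}. By Lemma \ref{lem:lc}, $v'$ is balanced. It is not toric, because a toric valuation $\theta$ satisfies $\theta(\fa)\leq m\theta(\kappa)=mA(\theta)$.
\end{proof}

\begin{lemma}\label{lem:central}
Suppose that $S$ is graded by $\Gamma$. Let $\widetilde S$ be its normalization in the Galois closure of $\Frac S/\Frac R$. Suppose that the Galois group is generated by the inertia groups of prime divisors of $\Spec\widetilde S$. If a balanced valuation $v$ satisfies $\tau(v)\leq A(v)$, then $v$ comes from a grading of $R$. In particular, $\gr_vR\cong R$ is normal.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_s$ be the extensions of $v$. Let $P$ be the polytope of points of degree $\kappa$ in $\Cone(\Xi)$. Taking norms shows that $\min_iv_i\leq\tau(v)\leq A(v)$ on $P$. Put
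\[
P_0=\{\chi\in P:v_i(\chi)\geq A(v)\text{ for all }i\}.
\]
Let $\alpha$ be a highest weight vector in the $\GG$-module generated by $r$, and pair it with the section $\sigma$ from (S4). The resulting function has degree $\kappa$, satisfies $v_i\geq A(v)$ for all $i$, and vanishes on every Borel-stable prime divisor. So its weight lies both in $P_0$ and in the interior of $\Cone(\Xi)$.

Choose a rational point $\chi_0$ in the relative interior of $P_0$. It lies in the interior of $\Cone(\Xi)$. The set $I=\{i:v_i(\chi_0)=A(v)\}$ is nonempty. Near $\chi_0$, the inequalities $v_i\geq A(v)$ for $i\in I$ define $P_0$, and they force equality. Hence the $v_i$ with $i\in I$ positively span a linear subspace modulo the toric valuations. By (S2), they define gradings of $S$. Let $T'$ be the torus of automorphisms of $S$ generated by $T$ and these gradings. By the previous paragraph, $r$ is a $T'$-eigenvector. We must show that $T'$ preserves $R$.

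Put $S_*=\bigoplus_m\bigoplus_{\chi\in mP_0}V_\chi$ and $R_*=R\cap S_*$. Then $S_*$ is finite over $R_*$ by Remark \ref{rmk:basic}(3). Remove the base locus of $R_*$ from $\Spec R$, $\Spec S$ and $\Spec\widetilde S$. Let $F_R$, $F_S$ and $\widetilde F$ be the generic fibres of the resulting maps to $\Proj R_*$.

We claim that $F_S$ is a $T'$-torsor over the function field of $\Proj S_*$. Let $h\in V_{m\chi_0}$ be a highest weight vector. Then $\{h\neq0\}$ is the open Borel orbit, on which $T'$ acts freely. Since $v_i(\chi_0)>A(v)$ for $i\notin I$, the $T'$-invariants of $S[h^{-1}]$ form the degree zero part of $S_*[h^{-1}]$. This proves the claim.

The divisor of $r$ is $T'$-stable, so it misses $F_S$. Thus $F_S\to F_R$ is \'etale in codimension one, and $\widetilde F\to F_S$ is \'etale by purity. Therefore $\widetilde F$ is a torsor, over its field of constants, under a torus $\widetilde T$ isogenous to $T'$. This torus acts on $\widetilde S$. The units on $\widetilde F$ are exactly the $\widetilde T$-eigenfunctions in $\Frac\widetilde S$, so the Galois group permutes these eigenfunctions.

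Let $g\neq1$ lie in the inertia group of a prime divisor $D$. Then $D$ lies over a branch divisor, so it misses $\widetilde F$. Hence it lies in the base locus or does not dominate $\Proj R_*$. In both cases it is $\widetilde T$-stable. For an eigenfunction $\phi$, the eigenfunction $g\phi/\phi$ restricts to a root of unity on $D$, so it has weight zero. Thus $g$ commutes with $\widetilde T$. By hypothesis the whole Galois group does, so $\widetilde T$ preserves $R$.
\end{proof}

\section{The terminal cover and its horospherical stack}\label{sec:terminal}

From now on, $R\subseteq S$ is the Cox cover from Example \ref{ex:cox}.

\begin{notation}[Terminal cover]\label{not:terminal}
Apply Proposition \ref{prop:degenerate} for as long as possible. The rank of the grading increases at each step, so this stops after some number $k$ of steps. Call the result $\bR\subseteq\bS$. From now on $\Gamma$, $T$, $K$ and $K'$ refer to this cover. As a $\Pic(Y)$-graded $G$-module, $\bS$ embeds in $S$.

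Composing the $k$ valuations lexicographically gives a valuation $w$ with $\bR=\gr_wR$. Composing their chosen extensions gives a $G$-invariant extension $w'$. The value group $\Lambda$ of $w$ on $\C(Y)$ is the kernel of $\Gamma\to\Pic(Y)$, and it has rank $k$. Let $Z\subseteq Y$ and $Z'\subseteq X$ be the centres of $w$ and $w'$.

Let $\fD$ be the span of the homogeneous derivations of $\bR$ which are induced by derivations of $R$. It is a Lie algebra and an $\bR$-module. By Proposition \ref{prop:degenerate}, it contains all trace fields of $\bR\subseteq\bS$.
\end{notation}

\subsection{Smoothness}

Fix a very ample $\cL$ on $Y$ such that $\bigoplus_m\gr_wH^0(Y,\cL^m)$ is generated in degree one. The sections $s$ of $\cL$ which do not vanish identically on $Z$ have initial forms of one common degree $\lambda\in\Gamma$. The rings $\gr_w\C[Y_s]$ glue to a variety $\cN$, affine over $Z$. The complement $\cT_0\subseteq\Spec\bR$ of the base locus of $\bR_\lambda$ is a torsor over $\cN$ under the torus dual to $\Pic(Y)$.

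\begin{proposition}[Smoothness of the normal cone]\label{prop:smooth}
The varieties $Z$ and $\cN$ are smooth and simply connected. Locally on $Z$, the variety $\cN$ is the product of $Z$ with a $\Lambda$-graded affine space $V$.
\end{proposition}

\begin{proof}
Put $U=Y_s$ with $s$ as above. For a linear function $\ell$ on $\Lambda$, let $E_\ell$ be the derivation which multiplies an element of degree $\gamma$ by $\ell(\gamma)$. We first show that $E_\ell$ on $\gr_w\C[U]$ is induced by a derivation of $\C[U]$.

Let $O\subseteq Z'$ be an orbit, and consider the chart $X_O=Q_u\times Z_O$. The valuation ideals of $w'$ are $Q$-stable, so they are extended from $L$-stable ideals of $\C[Z_O]$. By Definition \ref{def:LH}, the value of $w'$ on a simple summand of $\C[Z_O]$ is an additive function of its central character. So there is $z$ in the centre of $\operatorname{Lie}L$ such that the derivation $1\otimes z$ induces $E_\ell$ on $\gr_{w'}\C[X_O]$. This derivation differs from the vector field of $z\in\fg$ by a $\C[Q_u]$-linear combination of vector fields from $\operatorname{Lie}Q_u$.

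The translates of these charts cover $Z'$. Hence $E_\ell$ is a section of the $\cO_{Z'}$-module of derivations of $\gr_{w'}\cO_X$ generated by $\fg$. On the affine set $Z'\cap f^{-1}U$ we can therefore write $E_\ell=\sum_ja_j\xi_j$, with $a_j$ regular and $\xi_j\in\fg$. The $a_j$ are integral over $\C[Z\cap U]$, so they lie in $\bS[(\ini s)^{-1}]$. Taking traces, we get
\[
E_\ell=\sum_j\Tr(a_j\,\cdot\,)\circ\xi_j\qquad\text{on }\gr_w\C[U].
\]
Up to a power of $\ini s$, the right side is a sum of trace fields. So it is induced by a derivation $\theta_\ell$ of $\C[U]$, which we may choose linearly in $\ell$.

Extend $s$ to a basis $s,s_1,\dots,s_N$ of $H^0(Y,\cL)$ adapted to $w$, and put $\phi_j=s_j/s$. Every $\phi\in\C[U]$ is a linear combination of monomials in the $\phi_j$ of value at least $w(\phi)$. Fix such expressions for $\theta_\ell\phi_j-\ell(w(\phi_j))\phi_j$, with $\ell$ in a basis. Also fix lifts of generators for the relations among the initial forms of $s,s_1,\dots,s_N$. Only finitely many values occur in these data. Choose an integral $\ell$ which preserves the strict inequalities among these values, the $w(\phi_j)$, and $0$.

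Filter $\C[U]$ by the $\ell$-weight of monomials. The associated graded ring is again $\gr_w\C[U]$, as one sees by comparing Hilbert functions in the section ring of $\cL$. The filtration is cofinal with the powers of the ideal of $Z$, and $\theta_\ell$ acts on its $m$-th graded piece by the scalar $m$. Decomposing into eigenspaces therefore identifies the completions of $\C[U]$ and $\gr_w\C[U]$ along $Z$.

Since $Y$ is smooth, $\cN$ is smooth along $Z$. Over $Z\cap U$, the $\Gm$-action defined by $\ell$ contracts $\cN$ to its fixed locus $Z$. So $\cN$ and $Z$ are smooth, and the local product structure follows from Bia{\l}ynicki-Birula's theorem. Finally, $Z$ is projective and dominated by the rational variety $Z'$, so it is simply connected.
\end{proof}

We now discard the graded pieces of $\bS$ whose degrees are not in $\Gamma$. This does not change $K'$, and the trace fields still lie in $\fD$.

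\begin{corollary}\label{cor:nobalanced}
Every balanced valuation of $\bR\subseteq\bS$ is toric.
\end{corollary}

\begin{proof}
The Galois closure of $\Frac\bS/\Frac\bR$ is obtained by base change from that of $K'/K$, so it is $T$-equivariant. Its quotient by the subgroup generated by inertia is \'etale over $\cT_0$ by purity. This quotient descends to $\cN$, so it is trivial. Thus the hypothesis of Lemma \ref{lem:central} holds. If there were a non-toric balanced valuation, then Lemma \ref{lem:kollar} or Lemma \ref{lem:central} would allow one more degeneration.
\end{proof}

\subsection{The quotient stack}

Let $\cT\subseteq\Spec\bR$ be the open set of points with finite stabilizer in $T$. Put $\cW=[\cT/T]$, and let $\cL_\gamma$ be the line bundle on $\cW$ defined by $\gamma\in\Gamma$. Let $\cW'\to\cW$ be the finite cover defined by $\bS$, and let $W'\to W$ be the map of coarse spaces.

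\begin{proposition}[Structure of $\cW$]\label{prop:W}
\leavevmode
\begin{enumerate}[leftmargin=1cm]
\item The stack $\cW$ is a fibre product over $Z$ of locally trivial bundles of weighted projective stacks.
\item There are linear functions $u_1,\dots,u_e$ on $\Gamma$ with the following property. If all $u_i(\gamma)\geq0$, then $\bR_\gamma=H^0(\cW,\cL_\gamma)$. Otherwise $\bR_\gamma=\bS_\gamma=0$.
\item If a nonzero ideal sheaf on $W$ generates an ideal on $W'$ with $G$-stable integral closure, then it is trivial. Every effective divisor on $W$ is semiample.
\end{enumerate}
\end{proposition}

\begin{proof}
By Corollary \ref{cor:nobalanced}, the Rees valuations of a balanced ideal are toric. The centre of a toric valuation is fixed by a one-parameter subgroup. So balanced ideals have no zeros on $\cT$. In particular $\cT\subseteq\cT_0$, and if $\bR_\gamma\neq0$, then $\bR_{m\gamma}$ has no base point on $\cT$ for divisible $m$.

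Choose any $k$ coordinates on $V$ with independent weights. A point at which exactly these coordinates are nonzero lies in $\cT$. Let $\gamma_j$ be the weight of any other coordinate, and apply the previous paragraph to $N\lambda+\gamma_j$ with $N\gg0$. We find that $\gamma_j$ lies in the cone spanned by the $k$ chosen weights. Hence all weights lie on $k$ independent rays. Write $V=V_1\times\dots\times V_k$ accordingly. Then $\cT$ is the locus where no component in $V_i$ vanishes. This proves (1).

A prime divisor outside $\cT$ is fixed pointwise by a one-parameter subgroup, so its valuation is toric. Let $u_1,\dots,u_e$ be these valuations. Then (2) follows because $\bR$ is normal and $\bS$ is integral over it.

By (1) and (2), $W$ is projective and $W'$ is a projective spherical $G$-variety. The first part of (3) follows from Corollary \ref{cor:nobalanced} and Remark \ref{rmk:basic}(4), applied to Rees valuations. The second part follows by applying the first to the base ideal of a divisible multiple, as in Remark \ref{rmk:basic}(2).
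\end{proof}

In particular, $W$ is $\Q$-factorial and its smooth locus is simply connected. Its cone of curves is polyhedral, and all of its contractions are of fibre type.

\begin{proposition}[$\cW$ is a horospherical stack]\label{prop:product}
We have $\cW\cong W_0\times\cW_1\times\dots\times\cW_m$, where the factors satisfy the following conditions.
\begin{enumerate}[leftmargin=1cm]
\item $W_0$ is a flag variety of $G$. For each line bundle $\mathcal M$ on $W_0$, the subspace $H^0(W_0,\mathcal M)\subseteq H^0(W',\mathcal M)$ is $G$-stable.
\item For $j\geq1$, $\cW_j$ is a weighted projective stack of positive dimension to which the action of $G$ does not descend.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widetilde W\to W$ be the Galois closure of $W'\to W$. Its Galois group is generated by the inertia groups of prime divisors. Let $g$ lie in the inertia group of $D\subseteq\widetilde W$, and let $\Delta\subseteq W$ be the image of $D$. For $\xi\in\fg$, consider the derivation
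\[
\eta(h)=\xi h-g(\xi h),\qquad h\in K,
\]
extended to the algebraic closure of $K$. If $h$ is regular at the generic point of $\Delta$, then $\eta(h)$ vanishes on $D$. By Blanchard's lemma, $\eta$ preserves the algebraic closure of the function field of any contraction of $W$. Suppose that $\eta\neq0$.

\smallskip
\textit{Step 1: $\Delta$ is positive on exactly one extremal ray.}
The divisor $\Delta$ is nef and nonzero, so it is positive on some ray. Let $\varphi:W\to W''$ be the contraction of this ray. Then $\Delta$ dominates $W''$, so $\ord_D$ is trivial on elements algebraic over $\C(W'')$. Hence $\eta$ kills $\C(W'')$. This cannot hold for two rays, because the product of their contractions is finite onto its image.

Let $\psi:W\to F$ be the contraction defined by $\Delta$. It contracts all the other rays. So $F$ has Picard number one and $(\psi,\varphi)$ is finite. In particular, $\eta$ does not kill $\C(F)$.

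\smallskip
\textit{Step 2: $(\psi,\varphi):W\to F\times W''$ is surjective.}
Let $K_1\subseteq\C(F)$ be the field of definition of the image in $W''$ of the generic fibre of $\psi$. We must show that $K_1=\C$. The ideal of this image is stable under applying $\eta$ to coefficients, so $\eta$ kills $K_1$. Thus $K_1$ has smaller transcendence degree than $\C(F)$. The algebraic closure $K_1'$ of $K_1$ in $K'$ is determined by the algebraic closures of $\C(F)$ and $\C(W'')$, so it is $G$-stable.

Suppose that $h\in K_1$ is nonconstant. Let $s_0$ be the canonical section of a Cartier multiple of its polar divisor on $W$. Resolve equivariantly the rational fibration of $W'$ defined by $K_1'$. The horizontal components of the divisor of $s_0$ are then exceptional, hence $G$-stable. So $as_0/s_0\in K_1'$ for all $a\in G$.

It follows that the sections $s$ on $W'$ with $s/s_0^d\in K_1'$, for $d\geq0$, form a $G$-stable algebra. Its weight monoid is cut out by a linear subspace, so it is finitely generated. It is integral over the corresponding algebra on $W$. By Proposition \ref{prop:W}(3), the latter has no base points. It therefore defines a morphism which factors through $F$, and which is neither constant nor finite on $F$. This is impossible, since $F$ has Picard number one.

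\smallskip
\textit{Step 3: $(\psi,\varphi)$ is an isomorphism.}
The map $W'\to F\times W''$ factors through the equivariant finite map from $W'$ to the product of the two Stein factorizations. Suppose that a ramification divisor of $(\psi,\varphi)$ dominates both factors. Then every divisor of $W'$ above it is ramified for this equivariant map, hence is $G$-stable. This contradicts Proposition \ref{prop:W}(3).

By purity, $(\psi,\varphi)$ is \'etale over a product $U_F\times U''$ of dense open sets. The monodromy actions of $\pi_1(U_F)$ and $\pi_1(U'')$ commute. Each is transitive, because the general fibres of $\varphi$ and $\psi$ are irreducible. So an element of either group acts with cycles of equal length. Thus a loop around a prime divisor of $F$ or $W''$ acts nontrivially only if the fibre over that divisor is multiple.

One of $\varphi$ and $\psi$ has no multiple fibres in codimension one. If the ray is contracted by $W\to Z$, then $\varphi$ is a locally trivial bundle. Otherwise $\psi$ factors through the smooth variety $Z$. The general fibre of $Z\to F$ is then unirational, since it is dominated by a fibre of an equivariant map on $W'$. So \cite{GHS03} excludes multiple fibres.

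The smooth loci of $F$ and $W''$ are simply connected. Indeed, that of $W$ is, and a nef divisor cannot map to a subset of codimension at least two. So one of the two transitive actions is trivial, and $W\cong F\times W''$. In the first case above, $F$ is a weighted projective fibre. In the second case $F$ is a direct factor of $Z$, so it is smooth. Then $F$ is a projective space by Proposition \ref{prop:rankone}, applied to the Stein factorization of $W'\to F$. The hypothesis on divisors there follows from Proposition \ref{prop:W}(3).

\smallskip
\textit{Step 4: conclusion.}
Splitting off all the factors obtained in this way gives $W=W_0\times W_1\times\dots\times W_m$, where every $\eta$ kills $\C(W_0)$. Let $s$ be a nonzero section of a line bundle on $W_0$. The function $\xi s/s-g(\xi s/s)$ does not depend on $s$. Passing to a base point free power, we see that it is regular on $\widetilde W$ and vanishes on $D$. So it is zero, and $\xi s$ is Galois invariant. Hence $G$ preserves the spaces of sections on $W_0$, and it acts on $W_0$. The action is transitive by Proposition \ref{prop:W}(3).

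Finally, let $\Delta$ be a divisor along which $\cW\to W$ is ramified. Let $W_j'$ be the Stein factorization of $W'\to W_j$. Suppose that $\Delta$ is not pulled back from any $W_j$ with $j\geq1$. Then the equivariant map $\cW'\to W_0\times\prod_{j\geq1}W_j'$ is ramified along every divisor above $\Delta$, which again contradicts Proposition \ref{prop:W}(3). A smooth separated Deligne--Mumford stack with trivial generic stabilizer is determined by its coarse space and its ramification indices \cite{GS17}. So the decomposition of $W$ lifts to $\cW$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The idea is to show, one variable at a time, that the coordinates of the stacks $\cW_j$ are free variables of $\bR$ whose partial derivatives lie in $\fD$. We then lift the resulting reductive group from $\bR$ to $R$.

\subsection{Free variables}

Fix $j\geq1$. Let $C$ be the graded polynomial ring of $\cW_j$, which has at least two variables. Let $C'=\bigoplus_dH^0(\cW',\cO_{\cW_j}(d))$, with a chosen linearization. This ring is normal, multiplicity free for $G\times\Gm$, and finite over $C$. So it is Cohen--Macaulay, hence free over $C$.

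Call an integer $d$ \textit{realized} if there is $\gamma\in\Gamma$ with $\cL_\gamma\cong\cO_{\cW_j}(d)$ and $u_i(\gamma)=0$ for all $i$. Such a $\gamma$ is unique, since $\bR$ has only constant units. The realized integers form a group.

By Propositions \ref{prop:W}(2) and \ref{prop:product}, each nonzero $\bR_\gamma$ is the tensor product of a graded piece of $C$ with spaces of sections on the other factors. So elements and derivations of $C$ of realized degree define elements and derivations of $\bR$. Likewise, a $C$-linear map $\nu:C'\to C$ of realized degree defines an $\bR$-linear map $\bS\to\bR$. To obtain it, take the trace to the tensor product in which $C$ is replaced by $C'$, and then apply $\nu$. The corresponding trace field has the form
\begin{equation}\label{eq:field}
\nu\circ\xi|_C+\nu(1)\,\xi'.
\end{equation}
Here $\xi'$ has degree zero, and it acts on each $\bR_\gamma$ only through the other tensor factors and a scalar.

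\begin{lemma}[Lifting a variable]\label{lem:variable}
Let $x\in C$ be homogeneous, and let $\partial$ be a homogeneous derivation of $C$ with $\partial x=1$. If $x\partial\in\fD$, then the degree of $x$ is realized and $\partial\in\fD$.
\end{lemma}

\begin{proof}
The derivation $\partial$ has negative degree, so it is locally nilpotent. Hence $C=(\ker\partial)[x]$, and $x\partial$ measures the degree in $x$. Lift $x\partial$ to a degree zero derivation $\theta$ of $R$ which preserves the filtration, and replace $\theta$ by its semisimple part. We get gradings $R=\bigoplus_{i\geq0}R(i)$ and $\bR=\bigoplus_{i\geq0}\bR(i)$ with $\gr_wR(i)=\bR(i)$.

The ideal $\bR({>}0)$ defines the closure of the divisor $\{x=0\}\subseteq\cT$, and $\bR(1)\neq0$. So the prime ideal $R({>}0)$ also has height one. Since $R$ is factorial, this ideal is generated by a homogeneous element $\widetilde x\in R(1)$. Thus $R=R(0)[\widetilde x]$ and $\bR=\bR(0)[\ini\widetilde x]$. In particular, the divisor of $\ini\widetilde x$ on $\Spec\bR$ is exactly the closure of $\{x=0\}$. So the degree of $x$ is realized, and $\ini\widetilde x=x$ after rescaling. The derivation $\theta/\widetilde x$ of $R$ induces $\partial$.
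\end{proof}

\begin{proposition}[All coordinates lift]\label{prop:variables}
The ring $C$ has homogeneous coordinates of realized degrees whose partial derivatives lie in $\fD$.
\end{proposition}

\begin{proof}
Suppose inductively that $C=C_p[y_1,\dots,y_p]$, where the $y_i$ have realized degrees and $\partial/\partial y_i\in\fD$. Then $\bR=\bR_p[y_1,\dots,y_p]$, where $\bR_p$ is the common kernel of these derivations. Any $\delta\in\fD$ can be written as
\[
\delta=\sum_\alpha y^\alpha\delta_\alpha+\sum_i\delta(y_i)\frac{\partial}{\partial y_i},
\]
where the $\delta_\alpha$ are derivations of $\bR_p$. Taking brackets with the $\partial/\partial y_i$ and subtracting multiples shows that each $\delta_\alpha$ lies in $\fD$.

Assume that $C_p\neq\C$, and let $\mathfrak n\subseteq C_p$ be its homogeneous maximal ideal. We claim that $\mathfrak nC'$ is not $G$-stable. If $p\geq1$, this follows from Proposition \ref{prop:W}(3), because $\mathfrak n$ has zeros on $\cW_j$. If $p=0$ and $\mathfrak nC'$ were stable, then the span of the variables of lowest degree would be stable. It would have no base points, by Proposition \ref{prop:W}(3) again, so it would generate $C$. Then the action would descend to $\cW_j$, contrary to Proposition \ref{prop:product}(2).

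So there are $\xi\in\fg$ and a homogeneous $x\in\mathfrak n$ with $\xi x\notin\mathfrak nC'$. Since $C'$ is free over $C$, there is a homogeneous $C$-linear map $\mu:C'\to C$ with $\mu(\xi x)\notin\mathfrak nC$. After rescaling, some monomial $y^\alpha$ has coefficient $1$ in $\mu(\xi x)$.

The map $\nu=x\mu$ has the same degree as $y^\alpha$, which is realized. Let $\delta\in\fD$ be its trace field \eqref{eq:field}. The element $\nu(1)$ has the same degree as $y^\alpha$ and is divisible by $x$, so it does not contribute to $\delta_\alpha$. Hence $\delta_\alpha=x\partial$, where $\partial$ is a homogeneous derivation of $C_p$ with $\partial x=1$. By Lemma \ref{lem:variable}, we can take $y_{p+1}=x$ and $C_{p+1}=\ker(\partial|_{C_p})$.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:variables} to every factor $\cW_j$. We get $\bR=\bR_0[x_1,\dots,x_n]$ with $\partial/\partial x_i\in\fD$, where $\bR_0$ now denotes the sum of the $\bR_\gamma$ for which $\cL_\gamma$ is pulled back from $W_0$. By Proposition \ref{prop:product}(1), $\bR_0$ is a $G$-stable subring of $\bS$.

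Let $G'=G\times\Gm^n$ act on $\bR$, with $G$ acting on $\bR_0$ and $\Gm^n$ scaling the variables. Its Lie algebra acts through $\fD$. Indeed, $x_i\partial/\partial x_i\in\fD$, and $\xi|_{\bR_0}$ is the coefficient $\delta_0$ in the expansion of the trace field $\delta=\Tr\circ\xi$ in the variables $x_i$.

Let $H$ be the group of graded automorphisms of $R$ which preserve the filtration by $w$. It is a linear algebraic group, and its Lie algebra consists of the degree zero derivations which preserve the filtration. So the image of $H\to\Aut(\bR)$ contains the image of $G'$. The kernel of this map is unipotent. By the existence of Levi subgroups, the action of $G'$ lifts to $R$. Since $G'$ is reductive, $R\cong\bR$ as $\Pic(Y)$-graded $G'$-modules.

Let $R_0\subseteq R$ be the ring of $\Gm^n$-invariants, so that $\gr_wR_0=\bR_0$. Lift the $x_i$ to $G'$-eigenvectors in $R$. Then $R=R_0[x_1,\dots,x_n]$. The graded $G$-module $R_0\cong\bR_0$ embeds in $\bS$, hence in $S$. So every $H^0(Y,\cL)$ is a multiplicity free $G'$-module, and $Y$ is spherical by (S1).
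\end{proof}

\appendix
\section{Targets of Picard number one}\label{sec:appendix}

Let $F$ be a Fano manifold of Picard number one, and fix a family of minimal rational curves on it. We use the following results; see \cite[Section 2]{Hwa08} and \cite{Ara06,HM04}.
\begin{enumerate}[leftmargin=1.4cm,label=(M\arabic*)]
\item A general member $\gamma$ meets a given divisor transversally and avoids a given subset of codimension two. We have $T_F|_\gamma=\cO(2)\oplus\cO(1)^p\oplus\cO^q$. Let $T_\gamma^+$ be the sum of the positive summands.
\item Suppose that a nonzero tangent vector at a general point lies in $T_\gamma^+$ for all $\gamma$ in a nonempty open set of the curves through that point. Then the variety of minimal rational tangents is a union of linear spaces.
\item In the linear case, there is a dominant \'etale morphism $U\to F$, where $U$ is a $\PP^{p+1}$-bundle over a smooth variety. The images of the fibres, which we call \textit{leaves}, have distinct tangent spaces at a general point.
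\end{enumerate}

The use of constant conormal components in the following proof comes from \cite{HM99,HM04}.

\begin{proposition}\label{prop:rankone}
Let $f:X\to F$ be a finite surjective morphism from a normal $G$-variety with an open orbit. Suppose that the preimage of every prime divisor of $F$ meets the open orbit, and that $\fg$ does not preserve $\C(F)$. Then $F$ is a projective space.
\end{proposition}

\begin{proof}
Since $F$ is simply connected, the Galois group of the Galois closure $\widetilde X\to F$ is generated by inertia. So there are $\xi\in\fg$ and $g$ in the inertia group of a divisor $D$ such that $\eta=\xi-g\circ\xi$ is nonzero. This $\eta$ is a section of the pullback of $T_F$ to $\widetilde X$, and it vanishes on $D$.

The image of $D$ is ample, so a general curve $\gamma$ has a lift $\widetilde\gamma$ which meets $D$. The component of $\eta$ in $T_F|_\gamma/T_\gamma^+\cong\cO^q$ is constant on $\widetilde\gamma$, hence zero. These lifts cover a dense subset of $\widetilde X$, so (M2) and (M3) apply. If $U\to F$ has degree one, then an open subset of $F$ is a projective bundle. Since $F$ has Picard number one, the base is then a point, and we are done.

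Suppose that the degree is $N>1$. The leaves have trivial normal bundle. So the normal component of any $\xi\in\fg$ is constant on each component of the preimage of a general leaf. Hence $G$ preserves the pullback of the family of leaves. By homogeneity, near each point of the open orbit this pullback consists of $N$ regular foliations $\mathcal F_1,\dots,\mathcal F_N$ with pairwise distinct tangent spaces.

Since $F$ is simply connected, the extension $\C(U)/\C(F)$ is branched along some prime divisor $\Delta$. Choose a component $E$ of $f^{-1}\Delta$ which meets the open orbit. Near a general point of $E$, the map $f$ is analytically the quotient by a cyclic group. A generator $\rho$ of this group fixes $E$ pointwise. It permutes the $\mathcal F_i$ by the monodromy around $\Delta$, which is nontrivial.

We show that $\rho$ nevertheless fixes every $\mathcal F_i$. If $\mathcal F_i$ is tangent to $E$, then $\rho$ fixes its tangent spaces along $E$, so $\rho\mathcal F_i=\mathcal F_i$. Otherwise a general local leaf of $\mathcal F_i$ crosses $E$. It maps into a smooth branch of a general leaf of $F$, and this branch is transversal to $\Delta$ by generic smoothness. The preimage of the branch is therefore smooth, so it coincides with the local leaf. It is also $\rho$-stable, so again $\rho\mathcal F_i=\mathcal F_i$. This is a contradiction.
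\end{proof}

\end{document}
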